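\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfW}{\mathbf{W}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frz}{\mathfrak{z}}
\newcommand{\frsp}{\mathfrak{sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim*}{Claim}

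\begin{document}

\title[Automorphic monodromy]{Irreducibility and Monodromy of Automorphic Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n$ over a CM or totally real field, where $n$ is arbitrary. We prove that for $\ell$ in a set of primes of density one, every $\ell$-adic Galois representation attached to $\pi$ is irreducible, even modulo $\ell$, and the identity component of the Zariski closure of its image is independent of $\ell$.
\end{abstract}

\maketitle

In \cite{La2}, Larsen used Nori's theory \cite{No} of subgroups of $\GL_n(\bbF_p)$ to give a criterion for a compact $p$-adic Lie group to have bounded index in the integral points of its Zariski closure. Images of Galois representations are among the main groups for which one wants such results. For a compatible system, an earlier theorem of his \cite{La1} shows that the semisimple part of the image is as large as the Zariski closure allows, for a set of primes of density one. Neither result says what the closure is. One expects it to be independent of $\ell$, and one expects it to act irreducibly when the system comes from a cuspidal automorphic representation $\pi$ of $\GL_n$.

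Suppose that $\pi$ is regular algebraic and polarizable. Barnet-Lamb, Gee, Geraghty, and Taylor \cite{BLGGT} combined \cite{La1} with potential automorphy to prove irreducibility for a set of primes of density one when the weight of $\pi$ is extremely regular. Patrikis and Taylor \cite{PT} obtained a set of positive density in general. For $n\le 6$, Xia \cite{Xi} obtained density one and Hui \cite{Hu} obtained all but finitely many primes. Feng and Whitmore \cite{FW} obtained density one provided that $7\nmid n$ and that either $4\nmid n$ or $n/4$ is prime. Systems of type $G_2$ are the subject of recent work of Dai \cite{Da}.

Here we prove irreducibility for a set of primes of density one with no condition on $n$ or on the weight, and we show that on this set the connected monodromy group is constant (Theorem~\ref{main}). We do not prove the full conjecture, since a set of primes of density zero remains.

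There are two main steps. First, we deduce from the vanishing of an adjoint Selmer group that complex conjugation is odd on every simple factor of the monodromy group of an irreducible member of the system. This reverses the usual use of the numerical coincidence of \cite{CHT}, and it makes every tensor factor potentially automorphic. The plan of splitting a system by potential automorphy is taken from \cite{Xi,FW}. Second, when the system splits no further, we carry the Weyl group from the primes of Patrikis and Taylor to a set of density one. For this we realize it inside the Galois groups of Frobenius polynomials, following ideas of Serre \cite{Se} and Larsen and Pink \cite{LP}, and count reflections by a theorem of Springer \cite{Sp}.

Throughout, $\Qbar\subset\bbC$, density means Dirichlet density, and $\Gamma_k$ is the absolute Galois group of $k$. Unless stated otherwise, $F$ is an imaginary CM field, with maximal totally real subfield $F^+$. The letter $\iota$ denotes an embedding $\Qbar\to\Qbar_\ell$, which is said to lie over $\ell$. A \emph{Frobenius element for $\iota$} is an element $\iota^{-1}\varphi\iota\in\Gamma_\bbQ$, where $\varphi\in\Gamma_{\bbQ_\ell}$ lifts Frobenius.

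A \emph{system} over $F$ is a family of continuous semisimple representations $r_\iota\colon\Gamma_F\to\GL_n(\Qbar_\ell)$ with the following property. There are a number field $E\subset\Qbar$ and polynomials $P_v\in E[x]$, given for almost all places $v$, such that for $v\nmid\ell$ the representation $r_\iota$ is unramified at $v$ and $r_\iota(\Fr_v)$ has characteristic polynomial $\iota P_v$. Any one member determines the system. We write $G_\iota$ for the identity component of the Zariski closure of $r_\iota(\Gamma_F)$, and $\frs_\iota$ for the derived algebra of its Lie algebra. We call $r_\iota$ \emph{strongly irreducible} if $G_\iota$ acts irreducibly. A system is \emph{automorphic} if it is attached to a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n(\bbA_F)$.

A representation $r$ of $\Gamma_F$ is \emph{odd} (totally odd polarized, in the language of \cite[\S2.1]{BLGGT}) if there are a character $\mu$ of $\Gamma_{F^+}$, equal to $-1$ on all complex conjugations, and, for some complex conjugation $c$, a nondegenerate symmetric form $B_c$ such that
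\begin{equation}\label{form}
B_c(r(g)x,r(cgc)y)=\mu(g)B_c(x,y)\qquad(g\in\Gamma_F).
\end{equation}
Suppose only that \eqref{form} holds for a nondegenerate symmetric $B_c$ and a character $\mu$ of $\Gamma_F$. Then $\mu(cgc)=\mu(g)$. For any other complex conjugation $c'$, the form
\begin{equation}\label{change}
B_{c'}(x,y):=B_c(x,r(cc')y)
\end{equation}
satisfies \eqref{form} for $c'$, and $B_{c'}(y,x)=\mu(cc')B_{c'}(x,y)$. So $\mu$ has an extension of the required kind if and only if all the forms \eqref{change} are symmetric.

We use the following known results, in which $(r_\iota)$ is an automorphic system and a bar denotes semisimplified reduction.

\begin{enumerate}
\item[(R1)] \cite[Theorem~2.1.1]{BLGGT} Each $r_\iota$ is odd and de Rham. Its Hodge--Tate weights at each embedding of $F$ are distinct, and they are bounded independently of $\iota$. For large $\ell$ it is crystalline at all $v\mid\ell$, with crystalline Frobenius polynomial $\iota P_v$. The roots of the $P_v$ are Weil numbers of a single weight.

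\item[(R2)] \cite[Proposition~5.3.2]{BLGGT} Let $F'/F$ be finite. For $\iota$ over a set of primes of density one, every irreducible constituent $s$ of $r_\iota|_{\Gamma_{F'}}$ has $\bar s|_{\Gamma_{F'(\zeta_\ell)}}$ irreducible.

\item[(R3)] \cite[Lemma~1.4.3, Corollary~4.5.2, Theorem~5.5.1]{BLGGT} Let $F'$ be an imaginary CM field and $\ell\ge 2d+2$ a prime unramified in $F'$. Let $s$ be an odd $\ell$-adic representation of $\Gamma_{F'}$ of dimension $d$, unramified almost everywhere, with $\bar s|_{\Gamma_{F'(\zeta_\ell)}}$ irreducible. Suppose that at each place above $\ell$, $s$ is the twist by a de Rham character of a crystalline representation whose Hodge--Tate weights at each embedding are distinct and differ by at most $\ell-2$. Then, for any $\iota_0$ over $\ell$, $s$ is the member at $\iota_0$ of a system over $F'$ which becomes automorphic over a finite CM extension.

\item[(R4)] \cite[Theorem~1.7]{PT} There are a CM field $M$, which we take to be Galois over $\bbQ$, and a set of primes of density one, such that $r_\iota$ is irreducible whenever $\iota$ lies over a prime in this set whose Frobenius on $M$ is complex conjugation.

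\item[(R5)] \cite{Th}, extending \cite{Al}. Let $V$ be the space of $r_\iota$. Let $\ad r_\iota$ be $\End(V)$, with $\Gamma_F$ acting by conjugation and $c$ acting by $X\mapsto -X^*$, where $X^*$ is the adjoint for $B_c$. If $r_\iota|_{\Gamma_{F(\zeta_{\ell^\infty})}}$ is irreducible, then $H^1_f(F^+,\ad r_\iota)=0$.

\item[(R6)] After enlarging $E$, there are representations $\rho_\ell$ over $\bbQ_\ell$ such that $\rho_\ell\otimes\Qbar_\ell=\bigoplus_{\tau\in\Gamma_\bbQ/\Gamma_E}r_{\iota\tau}$ \cite[Lemma~5.3.1]{BLGGT}. There is a finite Galois extension $K/F$ such that the Zariski closure $\bfG_\ell$ of $\rho_\ell(\Gamma_K)$ is connected for every $\ell$, and the rank of $\bfG_\ell$ is independent of $\ell$ \cite{Se}, \cite[\S6]{LP}. For $\ell$ in a set of density one, $\bfG_\ell$ is an unramified reductive group over $\bbQ_\ell$ \cite[Proposition~8.9]{LP}, \cite[Theorem~3.17]{La1}.
\end{enumerate}

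The Hodge--Tate cocharacters take values in $G_\iota$. Hence (R1) implies that every weight of a maximal torus of $G_\iota$ on $V$ has multiplicity one.

Given an automorphic system, we fix a set $\calL$ of primes of density one, contained in the sets provided by (R4), by (R6), and by (R2) for all fields between $F$ and $K$. We also require that each $\ell\in\calL$ be at least $2n+2$ and unramified in $K$ and $M$, and that the $r_\iota$ over $\ell$ be crystalline with Hodge--Tate weights differing by at most $\ell-2$. We shall remove sets of density zero from $\calL$ when convenient. A prime of $\calL$ is \emph{conjugating} if its Frobenius on $M$ is complex conjugation.

\begin{prop}\label{odd}
Let $(r_\iota)$ be automorphic, let $\iota$ lie over $\calL$, and suppose that $r_\iota$ is irreducible. For every complex conjugation $c$, the irreducible $G_\iota$-submodules of $V$ are mutually orthogonal for $B_c$, and $\frs_\iota$ has a Cartan subalgebra consisting of operators self-adjoint for $B_c$.
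\end{prop}

\begin{proof}
For a summand $U$ of the semisimple $\Gamma_{F^+}$-module $\ad r_\iota$, put
$$\chi(U)=\sum_{v\mid\ell}\dim_{\Qbar_\ell}D_{\mathrm{dR}}(U|_{\Gamma_{F^+_v}})/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim U^{c_v}.$$
Global duality \cite[II.2.2]{FP} gives
$$\chi(U)=h^1_f(U)-h^1_f(U^\vee(1))-h^0(U)+h^0(U^\vee(1)).$$

First take $U=\ad r_\iota$. By (R1), both sums defining $\chi(U)$ equal $[F^+:\bbQ]\,n(n-1)/2$. We have $h^0(U)=0$ by Schur's lemma, since $c$ acts on scalars by $-1$. We have $h^0(U^\vee(1))=0$, since $r_\iota$ and $r_\iota(1)$ have different determinants. By (R2) and (R5), $h^1_f(U)=0$. Therefore $h^1_f(U^\vee(1))=0$ as well. All four terms now vanish for every summand of $\ad r_\iota$, so $\chi$ vanishes on every summand.

Let $\frz$ be the commutant of $G_\iota$ in $\End(V)$. It is spanned by the projections onto the irreducible $G_\iota$-submodules. By \eqref{form}, the reductive Lie algebra $\frh=\frs_\iota\oplus\frz$ is stable under $\Gamma_{F^+}$. Let $N$ be its number of positive roots. Each root is a difference of two weights of $V$, so none vanishes on a Hodge--Tate cocharacter. Thus $\chi(\frh)=0$ says that
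$$\sum_{v\mid\infty}\dim\frh^{c_v}=[F^+:\bbQ]\,N.$$
By a theorem of E.~Cartan, the fixed space of an involution of $\frh$ has dimension at least $N$, with equality only if the involution is $-1$ on some Cartan subalgebra. So equality holds for every $c$. The resulting Cartan subalgebra consists of self-adjoint operators, and it is the sum of $\frz$ and a Cartan subalgebra of $\frs_\iota$. Both assertions follow.
\end{proof}

\begin{prop}\label{split}
Let $(r_\iota)$ be automorphic of dimension $n>1$, let $\iota_0$ lie over $\calL$, and suppose that $r_{\iota_0}$ is irreducible. Unless $r_{\iota_0}$ is strongly irreducible with $\frs_{\iota_0}$ simple, there is a CM field $F'$ between $F$ and $K$ for which one of the following holds:
\begin{enumerate}
\item $(r_\iota)=(\Ind_{F'}^F s_\iota)$ for a system $(s_\iota)$ over $F'$;
\item $(r_\iota|_{\Gamma_{F'}})=(s_{1,\iota}\otimes s_{2,\iota})$ for systems $(s_{1,\iota})$ and $(s_{2,\iota})$ over $F'$.
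\end{enumerate}
Each of the new systems has dimension less than $n$, is strongly irreducible at $\iota_0$, and becomes automorphic over a finite CM extension.
\end{prop}

\begin{proof}
Write $r=r_{\iota_0}$, and let $\ell$ be the prime under $\iota_0$. A finite extension $F'/F$ is CM as soon as $\Gamma_{F'}$ contains all products $cc'$ of two complex conjugations.

Suppose that $r$ is not strongly irreducible. The irreducible $G_{\iota_0}$-submodules of $V$ are pairwise non-isomorphic, and $\Gamma_F$ permutes them transitively. Let $V_1$ be one of them, $\Gamma_{F'}$ its stabilizer, and $s$ the representation of $\Gamma_{F'}$ on $V_1$. Then $F'\subset K$ and $r=\Ind_{F'}^F s$. By Proposition~\ref{odd} and \eqref{change}, every $r(cc')$ preserves $V_1$, so $F'$ is CM. The form $B_c$ is nondegenerate on $V_1$, so $s$ is odd. Now (R2) and (R3) give (1).

Suppose next that $r$ is strongly irreducible and that $\frs_{\iota_0}=\frs_1\oplus\frs_2$ is a sum of two nonzero ideals. Then $V=V_1\otimes V_2$, where $V_j$ is an irreducible $\frs_j$-module of dimension $n_j>1$ with one-dimensional weight spaces. By Proposition~\ref{odd}, each complex conjugation acts by $-1$ on a Cartan subalgebra, so it preserves every ideal. The stabilizer of $\frs_1$ in $\Gamma_F$ is therefore $\Gamma_{F'}$ for a CM field $F'\subset K$.

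The group $\Gamma_{F'}$ normalizes $\End(V_1)\otimes 1$, so it acts projectively on $V_1$. By Tate's lifting theorem (see \cite{Pa}), we can write $r|_{\Gamma_{F'}}=s_1\otimes s_2$ with $s_j$ continuous. As $\ell\nmid n_1$, every $\ell$-adic character is an $n_1$th power up to a character of finite order. After twisting, we may thus assume that $\det s_1$ has finite order. The projectivization, determinant, and reduction of $s_1$ are unramified almost everywhere, and so therefore are $s_1$ and $s_2$.

Adjunction for $B_c$ preserves each $\frs_j$, and hence the algebra $\End(V_j)$ which it generates. It follows that $B_c=B_{1,c}\otimes B_{2,c}$, where $B_{j,c}$ satisfies \eqref{form} for $s_j$ and a character $\mu_j$ of $\Gamma_{F'}$. By Proposition~\ref{odd}, the weight lines in $V_j$ of some Cartan subalgebra of $\frs_j$ are mutually orthogonal for $B_{j,c}$. So $B_{j,c}$ is symmetric. This holds for every $c$, and up to scalars the forms $B_{j,c}$ are related by \eqref{change}. Therefore $s_1$ and $s_2$ are odd, as are all their twists by characters.

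It remains to arrange the conditions at $\ell$. By \cite{DM}, if a tensor product of two nonzero local representations is crystalline, the factors become crystalline after twisting by mutually inverse characters. So for each place $v\mid\ell$ of $F'$ there is a character $\chi_v$ such that $s_1\chi_v^{-1}$ and $s_2\chi_v$ are crystalline at $v$. For $\tau\colon F'\to\Qbar_\ell$ inducing $v$, let $a_\tau$ be the Hodge--Tate--Sen weight of $\chi_v$ at $\tau$. Since $\det s_1$ has finite order, $n_1a_\tau\in\bbZ$ and $\mu_1$ has finite order. Hence \eqref{form} gives $a_{\tau c}\equiv-a_\tau\pmod\bbZ$.

Choose $b_\tau\equiv-a_\tau\pmod\bbZ$ with $b_{\tau c}=-b_\tau$. The CM field $F'$ has an algebraic Hecke character with Hodge--Tate weights $n_1b_\tau$. Taking an $n_1$th root up to finite order, we obtain a character $\psi$ of $\Gamma_{F'}$ with weights $b_\tau$. Each $\chi_v\psi$ has integral weights and is thus de Rham. Replace $s_1$ and $s_2$ by $s_1\psi$ and $s_2\psi^{-1}$. Their Hodge--Tate weights at each embedding are distinct and differ by at most $\ell-2$, and their reductions are irreducible on $\Gamma_{F'(\zeta_\ell)}$, because the same is true of their tensor product. So (R3) applies to both and gives (2).
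\end{proof}

For the systems to which Proposition~\ref{split} does not apply, we need two facts about Weyl groups. A \emph{cross} is a set $\{\pm e_1,\ldots,\pm e_m\}$, where $e_1,\ldots,e_m$ is a basis of a vector space and $m\ge3$.

\begin{lem}\label{weights}
Let $\Phi$ be an irreducible reduced root system spanning a $\bbQ$-vector space $Y$, and let $W$ be its Weyl group. Let $\Omega\subset Y$ be the set of weights of a nontrivial irreducible representation whose weights have multiplicity one, and let $A$ be the stabilizer of $\Omega$ in $\GL(Y)$.
\begin{enumerate}
\item The groups $A$ and $W$ have the same orbits on $\Omega$.
\item A reflection subgroup of $A$ with at least as many reflections as $W$ contains $W$.
\item The group $W$ is normal in $A$, and no proper subgroup of $W$ meets every $A$-conjugacy class in $W$.
\item The set $\Omega$ determines $\Phi$, except that a cross arises from exactly two root systems, of types $C_m$ and $D_m$.
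\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Theorem~4.6.3]{Ho}, the representation is minuscule, or a symmetric power of the standard representation of $A_m$ or of its dual, or the standard representation of $B_m$, or the representation of $C_3$ of highest weight $\omega_3$, or the $7$-dimensional representation of $G_2$.

The differences of elements of $\Omega$ generate the root lattice $Q$. The finite group $A$ preserves $Q$ and an inner product, which is $W$-invariant. So it preserves the set of shortest nonzero vectors in $Q$, which are the short roots. The automorphism group of the system of short roots is $\Aut(\Phi)$, except in type $C_4$. In that type $\Omega$ is a cross and $A=W$. In all cases, then, $W$ is normal in $A$, and $A/W$ is the group of diagram automorphisms fixing the highest weight. The list leaves three possibilities:
\begin{enumerate}
\item[(a)] $A=W$;
\item[(b)] $\Phi=A_{2k-1}$ with $k\ge3$, the representation is the middle exterior power, and $A=\{\pm1\}\times W$;
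\item[(c)] $\Phi=D_m$ with $m\ge3$, $\Omega$ is a cross, and $A=W(C_m)$.
\end{enumerate}
Case (c) includes the middle exterior power for $A_3$ and the half-spin representations of $D_4$.

In cases (b) and (c), $W$ is transitive on $\Omega$. This gives (1).

In case (b), the $(-1)$-eigenspace of an element of $W$ has dimension at most $k<2k-2$, so $-W$ contains no reflection. Thus (2) is clear in cases (a) and (b). In case (c), a reflection subgroup intransitive on the coordinate axes has at most $(m-1)^2+1<m(m-1)$ reflections. A transitive one is $W(C_m)$, $W(D_m)$, or a conjugate of $S_m$, and the last has only $m(m-1)/2$ reflections. This gives (2).

In cases (a) and (b), statement (3) is Jordan's theorem that a proper subgroup of a finite group misses some conjugacy class. In case (c), a subgroup meeting every $A$-class in $W$ maps onto $S_m$, by the same theorem. It also contains an element which changes exactly two signs. It therefore contains all even sign changes and equals $W$.

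Finally, $\Phi$ consists of the primitive vectors of $Q$ negated by reflections in $W$. Outside case (c), $W$ is the subgroup generated by the reflections in $A$. This gives (4).
\end{proof}

The next lemma is a consequence of \cite[Theorem~6.2]{Sp}. What matters for us is that the answer does not depend on $\gamma$.

\begin{lem}\label{springer}
Let $W$ be a finite reflection group on a $\bbQ$-vector space $Y$, and let $\gamma\in\GL(Y)$ have finite order and normalize $W$. The least common multiple of the characteristic polynomials of the elements of $W\gamma$ has degree $\dim Y+N$, where $N$ is the number of reflections in $W$.
\end{lem}

\begin{proof}
Choose basic invariants $f_i$ for $W$ on $Y_\bbC$, of degrees $d_i$, such that $f_i\circ\gamma=\epsilon_if_i$. A vector $y$ satisfies $w\gamma y=\zeta y$ for some $w\in W$ if and only if $f_i(y)=0$ for every $i$ with $\zeta^{d_i}\ne\epsilon_i$. The map $(f_i)$ is finite and surjective. So the largest dimension of a $\zeta$-eigenspace of an element of $W\gamma$ is the number of $i$ with $\zeta^{d_i}=\epsilon_i$. The least common multiple is therefore $\prod_i(x^{d_i}-\epsilon_i)$, and $\sum_i(d_i-1)=N$.
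\end{proof}

We return to an automorphic system. From now on $v$ denotes a place of $K$, and $P_v$ refers to the system restricted to $\Gamma_K$. Let $X_v\subset\Qbar^\times$ be the group generated by the roots of $P_v$ and their conjugates over $\bbQ$. We call $v$ \emph{good} if $X_v$ is free, of rank equal to the common rank of the $\bfG_\ell$.

If $v$ is good and $v\nmid\ell$, then $\rho_\ell(\Fr_v)$ generates a Zariski-dense subgroup of a maximal torus of $\bfG_\ell$. Given $\iota$ over $\ell$, evaluation at $\rho_\ell(\Fr_v)$ identifies the character group of this torus with $X_v$, compatibly with the action of $\iota^{-1}\Gamma_{\bbQ_\ell}\iota$. Let $\bfX_\ell$ and $\bfW_\ell$ be the character group and Weyl group of the based root datum of $\bfG_\ell$. We obtain an identification
\begin{equation}\label{ident}
X_v\cong\bfX_\ell,
\end{equation}
well defined up to $\bfW_\ell$. If $\ell\in\calL$, Frobenius acts on the based root datum by an automorphism $\phi_\ell$, and \eqref{ident} carries every Frobenius element for $\iota$ into the coset $\bfW_\ell\phi_\ell$.

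\begin{lem}\label{tori}
The good places have density one. Let $\iota_1,\ldots,\iota_k$ lie over distinct primes $\ell_1,\ldots,\ell_k\in\calL$, let $\sigma_j$ be a Frobenius element for $\iota_j$, and let $\gamma_j\in\bfW_{\ell_j}\phi_{\ell_j}$. Then there is a good place $v$, prime to the $\ell_j$, such that each $\sigma_j$ acts on $X_v$ as $\gamma_j$ under a suitable choice of \eqref{ident}.
\end{lem}

\begin{proof}
The first assertion follows from an argument of Serre \cite{Se}, which we recall. Let $v$ have degree one over a large prime $p$. The eigenvalues of $\rho_\ell(\Fr_v)$ have bounded degree and are units away from $p$. By (R1) and weak admissibility, their $p$-adic valuations lie in a finite set independent of $v$. By purity and Kronecker's theorem, a monomial in them is a root of unity exactly when all its $p$-adic valuations vanish, and its order is then bounded. So only finitely many lattices occur as the lattice of multiplicative relations among the eigenvalues. For those $v$ which are not good, $\rho_\ell(\Fr_v)$ therefore lies in a fixed proper closed subvariety of $\bfG_\ell$, stable under conjugation. These $v$ have density zero by the Chebotarev theorem.

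By Lang's theorem and the lifting of tori from the special fiber, the unramified group $\bfG_{\ell_j}$ has an unramified maximal torus on whose characters Frobenius acts as $\gamma_j$. Consider the regular semisimple elements of $\bfG^{\ad}_{\ell_j}(\bbQ_{\ell_j})$ which are conjugate in this group into the image of that torus. They form an open set having $1$ in its closure.

The image of $\Gamma_K$ in $\bfG^{\ad}_{\ell_j}(\bbQ_{\ell_j})$ is compact and Zariski-dense, and hence open. These images are virtually pro-$\ell_j$ for distinct primes, so the image of $\Gamma_K$ in their product is open too. The Chebotarev theorem now gives a set of places of positive density with the required tori, and one of these places is good.
\end{proof}

We write $X_v\otimes\bbQ$ additively. For good $v$, let $Y_v$ be the subspace spanned by the differences of the roots of $P_v$. Let $\Omega_v\subset Y_v$ be the set of roots of $P_v$, translated so that its barycenter is $0$, and let $A_v$ be its stabilizer in $\GL(Y_v)$. By purity, every complex conjugation acts by $-1$ on $Y_v$ and on all its conjugates under $\Gamma_\bbQ$.

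Whenever $v$ and $\iota$ appear together, we assume that $v\nmid\ell$. The roots of $P_v$ are then the weights of $r_\iota$. The roots of the group $G_\iota$ form a subset $\Phi_{v,\iota}\subset Y_v$, and its Weyl group is a reflection subgroup $W_{v,\iota}\subset A_v$. It is the image of $\bfW_\ell$ in $\GL(Y_v)$.

\begin{defn}
An automorphic system is \emph{simple} if, for every $\iota$ over a conjugating prime, $r_\iota$ is strongly irreducible and $\frs_\iota$ is a simple Lie algebra.
\end{defn}

\begin{prop}\label{roots}
Let $(r_\iota)$ be simple. After enlarging $M$ and removing a set of density zero from $\calL$, the following hold for all good $v$.
\begin{enumerate}
\item The stabilizer of $Y_v$ in $\Gamma_\bbQ$ is $\Gamma_{E_0}$, where $E_0\subset M$ is a totally real field independent of $v$. The sum $Z_v$ of the distinct conjugates of $Y_v$ is direct.
\item The set $\Phi_{v,\iota}$ is the same set $\Phi_v$ for all $\iota$ over conjugating primes, and $\Gamma_{E_0}$ preserves $\Phi_v$.
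\item If $\Omega_v$ is a cross and $\Phi_v$ has type $D_m$, then there is no $\iota$ over $\calL$ with $\frs_\iota=\frsp_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\iota$ lie over a conjugating prime. For each $\tau\in\Gamma_\bbQ$, exactly one simple factor of $\bfG_\ell$ over $\Qbar_\ell$ acts nontrivially on $r_{\iota\tau}$, and every simple factor arises in this way. Its root system is $\tau\Phi_{v,\iota\tau}$, which spans $\tau Y_v$. So the distinct $\tau Y_v$ are independent, and their sum is the span of the roots of $\bfG_\ell$.

Moreover $\tau Y_v=Y_v$ exactly when the same simple factor acts on $r_{\iota\tau}$ and on $r_\iota$, a condition which does not involve $v$. It defines an open subgroup $\Gamma_{E_0}$ containing all complex conjugations. Adjoining the Galois closure of $E_0$ to $M$, we obtain (1). Conjugating primes now split completely in $E_0$. We also have
\begin{equation}\label{stable}
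\tau\Phi_{v,\iota\tau}=\Phi_{v,\iota}\qquad(\tau\in\Gamma_{E_0}).
\end{equation}

The pairs $(Y_v,\Omega_v)$ for different $v$ are isomorphic. If they are not crosses, (2) follows from Lemma~\ref{weights}(4) and \eqref{stable}, and (3) is vacuous. Suppose that they are crosses, so $n=2m$. If $\frs_\iota=\frsp_n$ occurs over only finitely many primes of $\calL$, we remove those primes, and (2) and (3) follow.

Suppose instead that it occurs over infinitely many. By \eqref{stable}, $\Gamma_{E_0}$ preserves the root system $\{\pm e_i\pm e_j\}$ of type $D_m$ in $Y_v$. Let $\delta_v\colon\Gamma_{E_0}\to\{\pm1\}$ be the sign of the induced permutation of its Dynkin diagram. Take $\iota$ with $\frs_\iota=\frsp_n$ and a Frobenius element $\sigma$ for $\iota$, and let $f\ge1$ be minimal with $\sigma^f\in\Gamma_{E_0}$. The automorphism $\phi_\ell$ moves the corresponding simple factor of $\bfG_\ell$ through a cycle of length $f$. As $\gamma$ ranges over $\bfW_\ell\phi_\ell$, the action of $\gamma^f$ on the roots of this factor therefore ranges over $W(C_m)$. By Lemma~\ref{tori}, we can prescribe $\delta_v(\sigma^f)$ at any finite number of such primes at once. Hence there are infinitely many distinct characters $\delta_v$.

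On the other hand, if $\iota$ lies over a conjugating prime and $G_\iota$ has type $D_m$, then $\delta_v(\sigma)$ is determined by $\phi_\ell$ and is independent of $v$. The degree one primes of $E_0$ at which infinitely many distinct quadratic characters agree have density zero. After removing a set of density zero from $\calL$, the type is therefore $C_m$ for every $\iota$ over a conjugating prime. This gives (2), and (3) is vacuous.
\end{proof}

Let $W_v$ denote the Weyl group of $\Phi_v$.

\begin{prop}\label{spread}
Let $(r_\iota)$ be simple. After removing a set of density zero from $\calL$, we have $W_{v,\iota}\supset W_v$ for all $\iota$ over $\calL$ and all good $v$.
\end{prop}

\begin{proof}
We let $W_v$ act on $Z_v$ through its action on $Y_v$, and trivially on the other summands.

\begin{claim*}
For every finite Galois extension $L/\bbQ$ there is a good place $v$ such that the image of $\Gamma_L$ in $\GL(Z_v)$ contains $W_v$.
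\end{claim*}

Fix a good place $u$ and a complex conjugation $c$. Enlarge $L$ so that it contains $M$ and $\Gamma_L$ acts trivially on $Z_u$. For each $w\in W_u$, choose $\iota_w$ over a prime of $\calL$, with a Frobenius element $\sigma_w$ which agrees with $c$ on $L$. We take these primes distinct and prime to $u$. They are conjugating. Since $\sigma_w$ acts on $Z_u$ by $-1$, the coset $\bfW_\ell\phi_\ell$ for each of them acts on the span of the roots as $-\bfW_\ell$.

By Lemma~\ref{tori}, there is a good $v$ such that each $\sigma_w$ acts on $Z_v$ as $-w'$. Here $w'\in W_v$ is the image of $w$ under an isomorphism $(Y_u,\Omega_u)\to(Y_v,\Omega_v)$, which may depend on $w$. The element $c\sigma_w$ lies in $\Gamma_L$ and acts as $w'$. The elements $w'$ meet every $A_v$-conjugacy class in $W_v$, so they generate $W_v$ by Lemma~\ref{weights}(3). This proves the claim.

Put $L_0=M$. Inductively, let $v_i$ be given by the claim for $L_{i-1}$, and let $L_i\supset L_{i-1}$ be a finite Galois extension of $\bbQ$ such that $\Gamma_{L_i}$ acts trivially on $Z_{v_i}$. Identify each $(Y_{v_i},\Phi_{v_i})$ with a fixed root system $(Y,\Phi)$, with Weyl group $W$. For $\sigma\in\Gamma_\bbQ$, let $f\ge1$ be minimal with $\sigma^f\in\Gamma_{E_0}$, and put
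$$\gamma_i(\sigma)=\sigma^f|_{Y_{v_i}}\in\Aut(\Phi).$$
This depends only on $\sigma|_{L_i}$. If $g\in\Gamma_{L_{i-1}}$ acts on $Z_{v_i}$ as $w\in W$, then
$$\gamma_i(g\sigma)=w\gamma_i(\sigma),$$
because $g$ acts trivially on $\sigma^jY_{v_i}$ for $0<j<f$.

Choose $\sigma$ at random for Haar measure. Conditional on $\sigma|_{L_{i-1}}$, the distribution of $\gamma_i(\sigma)$ is invariant under $W$. So if $\{\gamma_j(\sigma):j<i\}$ contains no coset of $W$, then $\gamma_i(\sigma)$ lies outside this set with probability at least $1/|W|$. A new value can occur at most $|\Aut(\Phi)|$ times. Consequently the set
$$\Sigma_k=\bigl\{\sigma\in\Gamma_\bbQ:\{\gamma_1(\sigma),\ldots,\gamma_k(\sigma)\}\text{ contains a coset of }W\bigr\}$$
has measure at least $1-|W|\,|\Aut(\Phi)|/k$.

Let $\iota$ lie over a prime $\ell\in\calL$ prime to $v_1,\ldots,v_k$, and suppose that it has a Frobenius element $\sigma\in\Sigma_k$. Let $Y_\iota\subset\bfX_\ell\otimes\bbQ$ be the span of the differences of the weights of $r_\iota$, and let $W_\iota$ be the reflection group induced on it by $\bfW_\ell$. For each $i\le k$, the identification \eqref{ident} takes $Y_{v_i}$ to $Y_\iota$ and takes $\sigma^f$ into $\bfW_\ell\phi_\ell^f$. Thus $\phi_\ell^f$ preserves $Y_\iota$, and $\gamma_i(\sigma)$ has the same characteristic polynomial as an element of the coset $W_\iota\phi_\ell^f|_{Y_\iota}$.

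Since the $\gamma_i(\sigma)$ include a whole coset of $W$, Lemma~\ref{springer} shows that $W_\iota$ has at least as many reflections as $W$. By Lemma~\ref{weights}(2), $W_{v,\iota}\supset W_v$ for every good $v$.

This conclusion depends only on $r_\iota$, and hence only on $\iota|_E$. If $\sigma$ is a Frobenius element for $\iota$, then $\tau^{-1}\sigma\tau$ is one for $\iota\tau$. So the conclusion holds for all embeddings over $\ell$ provided that $\sigma\in\bigcap_\tau\tau\Sigma_k\tau^{-1}$, where $\tau$ runs over fixed representatives of $\Gamma_\bbQ/\Gamma_E$. This intersection is a union of cosets of $\Gamma_{L_k}$, and its measure tends to $1$ as $k\to\infty$. The proposition follows from the Chebotarev theorem.
\end{proof}

\begin{lem}\label{strong}
If one member of an automorphic system is strongly irreducible, then so is every irreducible member.
\end{lem}

\begin{proof}
An irreducible member which is not strongly irreducible is induced from a proper open subgroup, because its weights have multiplicity one. By Jordan's theorem, its trace vanishes on a coset of an open normal subgroup. By the Chebotarev theorem, the trace of every member vanishes on this coset. But the image of such a coset under a strongly irreducible representation spans the full matrix algebra, by Burnside's theorem.
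\end{proof}

\begin{thm}\label{main}
Let $F$ be a CM or totally real field, let $n\ge1$, and let $(r_\iota)$ be the system attached to a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n(\bbA_F)$. There exist a set $\calL$ of primes of density one and a split connected reductive subgroup $G\subset\GL_n$ over $\bbQ$ such that, for every $\ell\in\calL$ and every $\iota\colon\Qbar\to\Qbar_\ell$:
\begin{enumerate}
\item $r_\iota$ is irreducible, and so is $\bar r_\iota|_{\Gamma_{F(\zeta_\ell)}}$.
\item $G_\iota$ is conjugate to $G$ in $\GL_n$ over $\Qbar_\ell$.
\item If $F$ is imaginary, then $H^1_f(F^+,\ad r_\iota)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
If $F$ is totally real, we replace it by an imaginary quadratic extension over which the base change is still cuspidal. So assume that $F$ is imaginary. We prove the following assertion by induction on $n$, for all $F$ at once.

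\begin{quote}
$(*)$ There is a set $\calL$ of density one over which every $r_\iota$ is irreducible. Moreover, there is a finite extension $K'/K$ such that, for $v$ in a set of places of $K'$ of density one, the inverse image under $\iota$ of the set of eigenvalues of $\Fr_v$ on $\frs_\iota$ is the same for all $\iota$ over $\calL$ with $v\nmid\ell$.
\end{quote}

The second part remains true when $K'$ is enlarged. The case $n=1$ is trivial, so let $n>1$.

Suppose first that the system is simple, and let $\iota$ be as in Proposition~\ref{spread}. Fix a good $v$, and let $T$ be the maximal torus of $G_\iota$ containing $r_\iota(\Fr_v)$. By \eqref{form}, adjunction for $B_c$ preserves the group $G_\iota\bbG_m$. Since maximal tori are conjugate, there exists $h\in G_\iota$ such that adjunction for the form $B(x,y)=B_c(x,hy)$ preserves $T\bbG_m$. Then $B$ pairs the line of weight $\omega\in\Omega_v$ only with the line of weight $j(\omega)$, for some $j\in A_v$.

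Let $s$ be an irreducible subrepresentation of $r_\iota$. Its space is a sum of weight lines, and its set of weights is stable under $W_{v,\iota}\supset W_v$. By Lemma~\ref{weights}(1), this set is stable under $j$. So $B$ is nondegenerate on $s$. As $h$ preserves $s$, so is $B_c$. Thus every irreducible constituent of $r_\iota$ is odd, and by (R2) and (R3) each belongs to a system. Our system is the direct sum of these. It has an irreducible member, so there is only one summand, and $r_\iota$ is irreducible.

By Lemma~\ref{strong}, $r_\iota$ is strongly irreducible. The root system $\Phi_{v,\iota}$ is irreducible, since $W_{v,\iota}$ acts irreducibly on $Y_v$. Lemma~\ref{weights}(4), Proposition~\ref{roots}(3), and the inclusion $W_{v,\iota}\supset W_v$ now show that $\Phi_{v,\iota}=\Phi_v$ for every good $v$. The eigenvalues of $\Fr_v$ on $\frs_\iota$ are $1$ and the images under $\iota$ of the elements of $\Phi_{v,\iota}\subset X_v$. This proves $(*)$ for simple systems.

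If the system is not simple, then by (R4) Proposition~\ref{split} applies to some $\iota_0$ over a conjugating prime. We apply the induction hypothesis to the smaller systems, over fields where they are automorphic. By Lemma~\ref{strong}, their members are strongly irreducible over a set of primes of density one. Let $\iota$ lie over this set.

In case (1) of Proposition~\ref{split}, the conjugates of $s_\iota$ are irreducible $G_\iota$-modules permuted transitively by $\Gamma_F$. They are pairwise non-isomorphic, because the weights of $r_\iota$ have multiplicity one. So $r_\iota$ is irreducible.

In case (2), suppose that a simple ideal of $\frs_\iota$, with a root $\alpha$, acts nontrivially on both tensor factors. Then $s_{j,\iota}$ has weights $\omega_j$ and $\omega_j+\alpha$ for $j=1,2$. The weight $\omega_1+\omega_2+\alpha$ then occurs twice in $r_\iota$, which is impossible. So $\frs_\iota$ is the direct sum of its images on the two factors, and $r_\iota$ is strongly irreducible.

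In both cases, over a large enough finite Galois extension $K'$ of $F$, the $\Gamma_{K'}$-module $\frs_\iota$ is a subdirect product of the corresponding modules for the conjugates of $s_\iota$, or for $s_{1,\iota}$ and $s_{2,\iota}$. The set of eigenvalues of $\Fr_v$ on it is the union of the sets for those modules. This completes the proof of $(*)$.

Statements (1) and (3) follow from $(*)$, (R2), and (R5). For (2), choose a place $v$ as in $(*)$ which has degree one over a good place of $K$, and remove its residue characteristic from $\calL$. For every $\iota$ over $\calL$, the character group of a maximal torus of $G_\iota$ is identified with the group generated by the roots of $P_v$. The weights of $r_\iota$ do not depend on $\iota$, and by $(*)$ neither do the roots of $G_\iota$. The sum of the squares of the weights is a positive definite form on the cocharacters, invariant under the Weyl group, so the coroots do not depend on $\iota$ either. Let $G$ be the split group over $\bbQ$ with this root datum, embedded in $\GL_n$ by the representation with these weights. Then every $G_\iota$ is conjugate to $G$.
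\end{proof}

\end{document}
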